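\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\BB{\mathbb{B}}
\newcommand\cX{\mathcal{X}}
\newcommand\cA{\mathcal{A}}
\newcommand\cT{\mathcal{T}}
\newcommand\cO{\mathcal{O}}
\newcommand\Xbar{\overline{X}}
\DeclareMathOperator{\Int}{int}

\title[Strong approximation for $\A^1$-connected varieties]{Strong approximation for $\A^1$-connected varieties over function fields and an integral version of Tsen's theorem}
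\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Zhu proposed that strong approximation over the function field of a complex curve is governed by affine lines. We prove that every smooth $\A^1$-connected variety over such a field satisfies strong approximation away from any two places, provided that one of them avoids a finite exceptional set. For a simply connected variety, one place outside this set suffices. For the complement of a smooth, ample, rationally connected divisor, any single place suffices. This gives strong approximation for affine complete intersections that are smooth at infinity in the optimal range of degrees. In particular, a nonsingular form of degree $d$ in more than $d$ variables represents a nonzero polynomial over $\CC[t]$ as soon as it does so everywhere locally. The proofs rest on a Runge theorem for sections with a single pole.
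\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Over the function field $K$ of a complex curve, the arithmetic of a variety is expected to be controlled by the rational curves on it. The first instance is Tsen's theorem, by which a form of degree $d$ in more than $d$ variables has a nontrivial zero in $K$. Graber, Harris and Starr \cite{GHS} extended it by showing that every smooth projective rationally connected variety over $K$ has a rational point. Hassett and Tschinkel \cite{HT06} proved weak approximation for these varieties at the places of good reduction, and conjectured it at all places. For integral points, the projective line should be replaced by the affine line and weak approximation by strong approximation. This paper carries out that replacement.

We first fix some terminology. Let $B$ be a smooth projective connected curve over $\CC$, let $K=\CC(B)$, and let $X$ be a smooth variety over $K$. For a finite set $S\subset B$ of places, $X$ satisfies \emph{strong approximation away from $S$} if $X(K)$ is dense in the restricted product of the spaces $X(K_v)$ with $v\notin S$. We call $X$ \emph{$\A^1$-connected} if, over $\overline K$, there are a variety $H$ and a morphism $H\times\A^1\to X$ such that evaluation at $0$ and $1$ gives a dominant map $H\to X\times X$. The following problem is the integral counterpart of the Hassett--Tschinkel conjecture, and underlies the work of Chen and Zhu \cite{CZ18,CZ19}.

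\begin{problem}\label{prob}
Does every smooth $\A^1$-connected variety over $K$ satisfy strong approximation away from a finite set of places?
\end{problem}

Colliot-Th\'el\`ene \cite{CT} proved strong approximation for homogeneous spaces of semisimple groups. Chen and Zhu \cite{CZ18} proved it for affine complete intersections that are smooth at infinity, under a bound on the sum of the \emph{squares} of the degrees. Their method needs certain spaces of affine lines to be rationally connected. Zariski density of integral points, a much weaker property, was obtained by Hassett and Tschinkel \cite{HT08} for log Fano varieties with smooth boundary; see also \cite{CZ19}. The usual technique of attaching curves in fibres to a section is of little help with Problem \ref{prob}, because each attached affine line creates a pole at a new place.

We call a place $v$ \emph{isotropic} for $X$ if $X$ contains a very free affine line defined over $K_v$ (Definition \ref{def:vf}). If $X$ is $\A^1$-connected, then all but finitely many places are isotropic (Lemma \ref{lem:vf}). Our first result therefore answers Problem \ref{prob} affirmatively.

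\begin{theorem}[Main Result, I]\label{thm:I}
Let $X$ be a smooth $\A^1$-connected variety over $K$, and let $S$ be a finite set of places containing an isotropic place. If $\#S\geq2$, or if $X$ is simply connected, then $X$ satisfies strong approximation away from $S$.
\end{theorem}

The simply connected case has the same form as the theorem of Kneser and Platonov for algebraic groups \cite[Chapter~7]{PR}. If $X$ is projective, we may choose the isotropic place away from any given finite set, so the theorem includes weak approximation at all places. We do not know whether every place is isotropic in general. For the most familiar examples, no condition on $S$ is needed.

\begin{theorem}[Main Result, II]\label{thm:II}
Let $\Xbar$ be a smooth projective variety over $K$ of dimension at least two, and let $D\subset\Xbar$ be a smooth, ample, rationally connected divisor. Let $Z\subset \Xbar$ be a closed subset of codimension at least two, possibly empty. Then $\Xbar\setminus(D\cup Z)$ satisfies strong approximation away from every nonempty finite set of places.
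\end{theorem}

For complete intersections this replaces the quadratic bound of Chen and Zhu by the optimal one.

\begin{corollary}\label{cor:ci}
Let $\Xbar\subset\PP^N_K$ be a smooth complete intersection of degrees $d_1,\dots,d_c$ and of dimension at least two, transverse to the hyperplane at infinity. Let $X=\Xbar\cap\A^N$. If $\sum d_i<N$, then $X$ satisfies strong approximation away from every nonempty finite set of places. If $\sum d_i\geq N$ and $X(K)\neq\emptyset$, then strong approximation fails away from every finite set.
\end{corollary}

\begin{corollary}\label{cor:tsen}
Let $P\in\CC[t][x_1,\dots,x_N]$, with $N\geq3$, be a form of degree $d<N$ which is nonsingular over $\CC(t)$, and let $0\neq a\in\CC[t]$. Then the equation
\[
P(x_1,\dots,x_N)=a
\]
has a solution in $\CC[t]$ if and only if it has a solution in $\CC[[t-c]]$ for every $c\in\CC$.
\end{corollary}

One cannot allow $d=N$ already when $N=2$. The equation $x^2-(t^3-t)y^2=t-2$ is everywhere locally solvable, and comparing degrees shows that it has no solution in $\CC[t]$.

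We deduce these results from an approximation theorem for holomorphic sections.

\begin{theorem}[Main Result, III]\label{thm:III}
Let $\infty\in B$, let $B^\circ=B\setminus\{\infty\}$, and let $\cX\to B^\circ$ be a smooth surjective quasi-projective morphism. Assume that its generic fibre is a simply connected variety for which $\infty$ is isotropic. Let $L\subset B^\circ$ be compact with $B\setminus L$ connected, and let $x$ be a holomorphic section of $\cX$ near $L$. Then $x$ is a uniform limit on $L$ of algebraic sections $B^\circ\to\cX$. These may be chosen to agree with $x$ to any given order at finitely many given points of $L$.
\end{theorem}

Let us explain the proof. We start with a section which is holomorphic except for a jump along a union of circles $\Gamma$. We remove the jump by finitely many moves, each of which slides the boundary values over a short arc along affine lines. To realize a move by a holomorphic section, we join the arc to $\infty$ by a slit, and slide along affine lines over the whole slit. The amount of sliding is a rational function which has a pole at $\infty$ and is tiny away from the slit. Near $\infty$ every move uses the same family of lines, and this keeps the section meromorphic there. A further difficulty is that the affine lines through a point may form a reducible variety, so the slit has to reach the correct component. We arrange this with a fixed collection of discs with prescribed monodromy, which can be reused for any number of moves.

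The displacement of poles is Runge's. Deforming sections by sprays is due to Gromov \cite{Gro}, and our gluing lemma is a form of Forstneri\v c's \cite[\S\S5.8--5.9]{For}. Making a spray parameter small by Runge approximation before gluing is a device of Kusakabe \cite{Kus}. On the analytic side, the closest results are Gournay's Runge theorem \cite{Gou}, the tight approximation property of Benoist and Wittenberg \cite{BW}, and the Oka property of rationally connected projective manifolds, proved by An, Du, Guo, Wang and Xie \cite{ADGWX}. These results concern proper targets, where one has no poles to confine to a prescribed place.

\begin{con}
A variety is quasi-projective and geometrically integral, and $n=\dim X\geq1$. Rational connectedness and simple connectedness are geometric notions. An $\A^1$-connected complex variety has finite fundamental group (Lemma \ref{lem:basic}), so simple connectedness may be tested on \'etale covers of $X_{\overline K}$ or on a general fibre of a model. A disc in $B$ is a smoothly bounded topological disc. Maps between spaces over $B$ commute with the projections to $B$.
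\end{con}

\section{Very free affine lines}

\begin{definition}\label{def:vf}
Let $X$ be a smooth variety over a field of characteristic zero. A \emph{very free family} on $X$ is a nonempty smooth scheme $H$ of finite type, with a morphism $e\colon H\times\A^1\to X$, such that both
\[
H\to X\times X,\quad h\mapsto(e(h,0),e(h,1)),\qquad\text{and}\qquad H\times\A^1\to TX,\quad (h,t)\mapsto\partial_te(h,t),
\]
are smooth. If the field is $K$, a place $v$ is \emph{isotropic} if some very free family has a $K_v$-point.
\end{definition}

Note that $e$ is then smooth. Very free families are supplied by the usual deformation theory of affine lines; see \cite[\S5]{KM} and \cite{CZ19}.

\begin{lemma}\label{lem:vf}
Let $X=\Xbar\setminus D$, with $\Xbar$ smooth and projective over $K$ and $D$ a simple normal crossings divisor. Let $k\supset K$ be a field, and let $f\colon\PP^1_k\to\Xbar$ be a morphism with $f(\A^1)\subset X$ and $f^*T_{\Xbar}(-\log D)$ ample. Then $f$ is a $k$-point of a very free family on $X$. If $X$ is $\A^1$-connected, then all but finitely many places are isotropic.
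\end{lemma}

\begin{proof}
Consider the $K$-scheme of maps $\PP^1\to\Xbar$ which send $\A^1$ to $X$ and have the same contact orders as $f$ with the components of $D$. Put $E=f^*T_{\Xbar}(-\log D)$. The tangent space at $f$ is $H^0(E)$, and the obstructions lie in $H^1(E)$. Since $H^1(E(-2))=0$, this scheme is smooth at $f$, and $H^0(E)$ surjects onto the restriction of $E$ to any subscheme of length two. A neighbourhood of $f$ is therefore a very free family.

Suppose that $X$ is $\A^1$-connected. After shrinking a family which dominates $X\times X$, we may assume that it has constant contact orders and is smooth over $X\times X$. For its members, $H^0(E)\to E_0\oplus E_1$ is onto, so $E$ is ample. Thus there is a very free family $H$ over $K$. The residue field of a closed point of $H$ embeds in $K_v$ whenever it is unramified over $v$.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $(H,e)$ be a very free family on $X$.
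\begin{enumerate}
\item If the ground field is $\CC$ and $H$ is connected, then $e(H\times\A^1)$ and $X$ have finite fundamental groups.
\item If $Y\to X$ is a finite \'etale morphism of varieties, then the fibre product $H\times_XY$, formed with $e(\cdot,0)$, is a very free family on $Y$.
\item If the ground field is $K$ and $Z\subset X$ is closed of codimension at least two, then every isotropic place for $X$ is isotropic for $X\setminus Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_0$ be a connected component of a nonempty fibre of $e(\cdot,0)$. The map $H_0\times\A^1\to e(H\times\A^1)$ is dominant, so the image of its fundamental group has finite index. The map is also null-homotopic. This proves (1), as $e(H\times\A^1)$ is open in $X$.

Statement (2) holds because every finite \'etale cover of $H\times\A^1$ comes from $H$. In (3), the set $e^{-1}(Z)$ has codimension at least two, so its image in $H$ is nowhere dense. By smoothness, a $K_v$-point of $H$ can be moved off the closure of this image.
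\end{proof}

To find isotropic places we deform rational curves off the boundary, as in \cite{HT08,CZ19}. We use Koll\'ar's theorem \cite{Kol99}: a smooth projective rationally connected variety over $k=\CC((t))$ which has a $k$-point receives a map from $\PP^1_k$ along which its tangent bundle is ample.

\begin{proposition}\label{prop:iso}
Let $\Xbar$ and $D$ be as in Theorem \ref{thm:II}. Then every place is isotropic for $\Xbar\setminus D$.
\end{proposition}

\begin{proof}
Let $k=K_v$. By \cite{GHS} and Koll\'ar's theorem there is $g\colon\PP^1_k\to D$ with $g^*T_D$ ample. Put $d=\deg g^*\cO(D)>0$ and $E=g^*T_{\Xbar}(-\log D)$. The extension
\[
0\to\cO\to E\to g^*T_D\to0
\]
comes from the Atiyah sequence of $\cO(D)|_D$. Its pullback under $dg$ is the Atiyah sequence of $\cO(d)$, so it does not split. It follows that $E$ is ample.

The divisor $D$ defines a smooth morphism $\Xbar\to[\A^1/\mathbb G_m]$ with relative tangent bundle $T_{\Xbar}(-\log D)$. Let $y$ be a linear form vanishing at $\PP^1\setminus\A^1$. Consider the $k$-scheme of triples $(f,\varphi,\lambda)$, where $f\colon\PP^1\to\Xbar$, $\lambda\in\A^1$, and $\varphi\colon f^*\cO(D)\cong\cO(d)$ carries the canonical section to $\lambda y^d$. As $H^1(E)=0$, the function $\lambda$ is smooth at any point $(g,\varphi,0)$. By the implicit function theorem over $k$ there are nearby $k$-points with $\lambda\neq0$. Lemma \ref{lem:vf} applies to these, because ampleness is an open condition.
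\end{proof}

\section{Approximation and gluing near a pole}

We recall the theorems of Runge and Mergelyan on $B$; see \cite{FFW}.

\begin{theorem}\label{thm:merg}
Let $Z\subsetneq B$ be a compact set whose complement has finitely many components, and choose a point in each of them. Every continuous function on $Z$ which is holomorphic on $\Int Z$ is a uniform limit of rational functions with poles only at the chosen points.

Suppose that $Z$ is a smooth arc, or a smoothly bounded domain with a smooth arc attached transversally at its endpoints. If the function is smooth on the arc and holomorphic near the domain, then the approximation can be made in the $C^1$ norm.
\end{theorem}

Fix $\infty\in B$, and a holomorphic function $\zeta$ on the complement of some other point of $B$ whose only zero is a simple zero at $\infty$. The compact sets on which we use $\zeta$ will lie in its domain. A vector-valued function of $z$, possibly with further parameters, is \emph{moderate} if it is $O(|\zeta(z)|^{-k})$ as $z\to\infty$ for some $k$, uniformly in the parameters.

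\begin{lemma}\label{lem:par}
Let $Z$ be as in the first part of Theorem \ref{thm:merg}, with $\infty\in\Int Z$, and let $\BB'\Subset\BB$ be concentric balls. Let $\xi(z,w)$ be continuous and moderate on $(Z\setminus\{\infty\})\times\BB$, holomorphic in $w$, and holomorphic in $z$ on $\Int Z\setminus\{\infty\}$. For all $\ell\geq0$ and $\varepsilon>0$ there are a neighbourhood $Z'$ of $Z$ and a holomorphic function $\xi'$ on $(Z'\setminus\{\infty\})\times\BB'$ with $|\xi'-\xi|\leq\varepsilon|\zeta|^\ell$ over $Z\setminus\{\infty\}$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_0+\zeta^\ell\xi_1$, where $\xi_0$ is a Laurent polynomial in $\zeta$ with coefficients holomorphic in $w$, and $\xi_1$ is holomorphic at $\infty$. Truncate the Taylor series of $\xi_1$ in $w$, and apply Theorem \ref{thm:merg} to its coefficients.
\end{proof}

We pass from functions to maps by retractions. Near $\infty$ we use the following form of the \L ojasiewicz inequality \cite[\S2.6]{BCR}.

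\smallskip
\noindent(\L)\quad\emph{If $M\subset\CC^d$ is closed and algebraic, then every open semialgebraic neighbourhood of $M\times\{0\}$ in $M\times\CC^N$ contains $\{(m,\eta):|\eta|\leq c(1+|m|)^{-k}\}$ for some $c,k>0$.}
\smallskip

\begin{lemma}\label{lem:retr}
Let $e\colon M\to Y$ be a smooth morphism of smooth complex varieties, with $M$ closed in $\CC^d$. There are an open semialgebraic neighbourhood $\cT\subset Y\times\CC^d$ of the graph of $e$ and a semialgebraic holomorphic submersion $R\colon\cT\to M$ such that
\[
e(R(y,\xi))=y,\qquad R(e(m),m)=m,\qquad |R(y,\xi)-\xi|\leq1 .
\]
\end{lemma}

\begin{proof}
As $M$ is affine, $T_{M/Y}$ has an algebraic complement $\mathcal N$ in $M\times\CC^d$. The map $\mathcal N\to Y\times\CC^d$ given by $(m,\nu)\mapsto(e(m),m+\nu)$ is \'etale along the zero section. Let $r(m)$ be the supremum of the $r\leq1$ for which it is an open embedding on $\{(m',\nu):|m'-m|<r,\ |\nu|<r\}$. The function $r$ is positive, Lipschitz and semialgebraic. By the triangle inequality, the map is an open embedding on $\{|\nu|<r(m)/2\}$. Let $\cT$ be the image of this set and $R$ the projection to $M$.
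\end{proof}

Let $\cX\to B^\circ$ be smooth and quasi-projective, with $\cX$ connected. By Jouanolou's device there is a torsor $J\to\cX$ under a vector bundle, with $J$ closed in some $\CC^N$. Apply Lemma \ref{lem:retr} to $J\to B^\circ$ and project to $\cX$. This gives a semialgebraic holomorphic submersion $R_0(z,\xi)\in\cX_z$, defined for $\xi$ near $J_z$, which restricts to the projection on $J_z$.

Let $Z\subset B^\circ$ be the union of finitely many disjoint closed discs and a finite graph. A continuous section of $\cX$ over $Z$ which is holomorphic near the discs lifts to a section of $J$ of the same kind. By Theorem \ref{thm:merg} and the map $R_0$, it is a uniform limit of sections holomorphic near $Z$.

\begin{lemma}\label{lem:glue}
Let $A_1,A_2$ be relatively compact open subsets of an open Riemann surface contained in $B$, such that $A_1\setminus A_2$ and $A_2\setminus A_1$ have disjoint closures. Put $A=A_1\cap A_2$, and let $\BB'\Subset\BB$ be products of balls. Let $F(z,w)\in\cX_z$ be holomorphic and submersive in $w$ near $\overline A\times\overline\BB$. Let $F_k(z,w)\in\cX_z$ be holomorphic on $A\times\BB$ and converge uniformly to $F$. For large $k$ there are holomorphic maps $\alpha_k\colon A_1\times\BB'\to\BB$ and $\beta_k\colon A_2\times\BB'\to\BB$, converging uniformly to $w$, such that
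\[
F(z,\alpha_k(z,w))=F_k(z,\beta_k(z,w))\qquad\text{on }A\times\BB'.
\]
\end{lemma}

\begin{proof}
Choose a holomorphic complement to $\ker\partial_wF$. After shrinking $\BB$ slightly, the inverse function theorem gives holomorphic maps $c_k\to0$, with values in this complement, such that $F_k(z,w)=F(z,w+c_k(z,w))$. A cutoff function and the Cauchy--Green operator in $z$ give a bounded linear splitting $c=S_1c-S_2c$ of the bounded holomorphic maps $c$ on $A\times\BB'$, with $S_ic$ bounded and holomorphic on $A_i\times\BB'$. By the Cauchy estimates, $c\mapsto c_k(z,w+S_2c)$ is a contraction of a small ball when $k$ is large. For its fixed point $c$, put $\alpha_k=w+S_1c$ and $\beta_k=w+S_2c$.
\end{proof}

\section{Discs with prescribed monodromy}

In this section and the next we work in the setting of Theorem \ref{thm:III}. Choose a connected affine very free family with a $K_\infty$-point, and spread it out to $H\to C$ over a dense open subset $C\subset B^\circ$. Put $M=H\times\A^1$, embedded as a closed subvariety of $\CC^d$. Let $e\colon M\to\cX$ be the evaluation map, and let $\cT$ and $R$ be given by Lemma \ref{lem:retr}. We write $t\cdot m$ for the translate of $m\in M$ by $t\in\CC$ in the second factor.

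We shrink $C$, using generic smoothness and the generic topological triviality of morphisms \cite[Corollaire~5.1]{Ver}, so that the following statements hold.
\begin{enumerate}
\item The map $H\to C$ factors through a finite \'etale cover $C'\to C$. The map $H\to C'$ is smooth and surjective. For $c\in C'$ over $b\in C$, the fibre $H_c$ is a connected very free family on the simply connected variety $\cX_b$.
\item The open sets $W_c=e(M_c)\subset\cX_b$ form a locally trivial fibration over $C'$.
\item There is a dense Zariski open set $U\subset\cX|_C$ over which $e$ is a locally trivial fibration, and the pair $(\cX|_C,U)$ is locally trivial over $C$.
\end{enumerate}
The connected components of the fibres of $e$ over $U$ form a finite covering space $V\to U$, with a map $V\to C'$. Each $V_c$ is a connected covering of $U_b$. In particular $U_b\subset W_c$.

By the implicit function theorem, there are a small closed disc $D_\infty\subset C\cup\{\infty\}$ around $\infty$ and a moderate holomorphic section $\mu$ of $M$ near $D_\infty\setminus\{\infty\}$. We may assume that $e\mu(\partial D_\infty)\subset U$. The section $\mu$ determines a sheet of $C'$ over $D_\infty\setminus\{\infty\}$, which we call the \emph{principal sheet}.

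We may assume that $L$ is nonempty and that $\zeta$ is defined off a point of $L$. Enlarge $L$ to a smoothly bounded compact set $L^+\subset B^\circ$ with connected complement, whose interior contains $L$ and $B^\circ\setminus C$. Since $\cX\to B^\circ$ is smooth and surjective, we can do this so that $x$ extends to a neighbourhood of $L^+$. A holomorphic section over a compact bordered domain has a tubular neighbourhood with a product structure. We may therefore perturb $x$ slightly, keeping its prescribed jets, and adjust $L^+$, so that $x(\partial L^+)\subset U$. Shrink $D_\infty$ so that it misses $L^+$, and fix a disc $\Delta_0$ disjoint from both sets.

The group $\pi_1(U|_{\Delta_0})\cong\pi_1(U_b)$, for $b\in\Delta_0$, acts on a fibre of $V\to U$. It also maps to the groups $\pi_1(W_c)$ with $c$ over $b$, which are finite by Lemma \ref{lem:basic}. Let $G$ be a finite quotient through which this action and all these maps factor. A section of $U$ over the boundary of a disc in $\Delta_0$ determines a conjugacy class in $G$, which we call its \emph{class}.

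\begin{lemma}\label{lem:box}
Let $g\in G$. Every disc in $\Delta_0$ contains a closed disc $Q$, with a holomorphic section of $\cX$ near $Q$ whose restriction to $\partial Q$ lies in $U$ and has the class of $g$.
\end{lemma}

\begin{proof}
Over the given disc, $\cX$ is simply connected. Hence $G$ is generated by conjugates of meridians around the divisorial components of $\cX\setminus U$. As $G$ is finite, $g$ is a product of conjugates of \emph{positively oriented} meridians. Each such meridian bounds a holomorphic section, over a tiny disc, which is transverse to the corresponding component. The components are horizontal, so we can take these discs to be disjoint.

Join the discs to a base point by arcs. Extend the sections continuously along the arcs, within $U$, so as to realize the conjugating elements. Now approximate by a holomorphic section, and let $Q$ be a thin neighbourhood of the resulting tree.
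\end{proof}

Using Lemma \ref{lem:box}, fix disjoint closed discs $Q_1,\dots,Q_h\subset\Delta_0$ with sections such that every conjugacy class of $G$ occurs $\#G$ times. Call a section \emph{admissible} if its restriction to each $\partial Q_i$ lies in $U$ and has the class just assigned to $Q_i$. This condition is open in the uniform topology.

\begin{lemma}\label{lem:switch}
Let $\Delta\subset\Delta_0$ be a closed disc with all the $Q_i$ in its interior, and let $\sigma$ be an admissible holomorphic section near $\Delta$. Let $p,p'\in\partial\Delta$ be distinct points of $\sigma^{-1}(U)$. Let $y,y'\in V$ lie over $\sigma(p)$ and $\sigma(p')$, and over the same sheet of $C'|_\Delta$. Then there is an embedded arc from $p$ to $p'$ in $\Delta\cap\sigma^{-1}(U)$, disjoint from the $Q_i$, along which $y$ continues to $y'$.
\end{lemma}

\begin{proof}
The set $\Delta\setminus\sigma^{-1}(U)$ is finite. Choose an embedded arc from $p$ to $p'$ which avoids this set and has all the $Q_i$ on its left. Join it to the discs $Q_i$ by disjoint paths avoiding the same finite set. Do so in such an order that the discs come in $\#G$ consecutive blocks, each of which contains every class.

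For any subset $I\subset\{1,\dots,h\}$ we can push the arc along these paths and around the discs $Q_i$ with $i\in I$. The arc stays embedded, and its monodromy is multiplied by the ordered product $\prod_{i\in I}g_i$. Here the $g_i$ are fixed elements, and each block of them meets every conjugacy class of $G$.

By Jordan's lemma, a proper subgroup of a finite group misses some conjugacy class. So each block generates $G$. Let $P_j$ be the set of ordered subproducts taken from the first $j$ blocks. If $P_{j+1}=P_j$, then $P_j$ is stable under multiplication by a generating set, and $P_j=G$. Thus $P_{\#G}=G$. Finally, $G$ acts transitively on the points of $V$ over $\sigma(p)$ which lie over a given sheet of $C'$.
\end{proof}

We now construct the section from which the proof starts. Let $\Omega\subset C\cup\{\infty\}$ be a compact connected smoothly bounded domain with $\infty\in\Int\Omega$. Put $\Gamma=\partial\Omega$ and $\Omega'=B\setminus\Int\Omega$.

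\begin{definition}
Let $u\colon\Omega\to\CC^N$ be continuous, and holomorphic on $\Int\Omega$. A \emph{thickening along $u$} is a holomorphic map $F(z,w)\in\cX_z$, defined for $z\neq\infty$ on a neighbourhood of the graph of $u$ in $B\times\CC^N$, with the following properties.
\begin{enumerate}
\item $F$ is submersive in $w$.
\item Near $(\infty,u(\infty))$ we have $F=e\circ\widetilde F$, where $\widetilde F$ is a moderate holomorphic map to $M$ lying over the principal sheet.
\end{enumerate}
The \emph{section} of the thickening is $\sigma(z)=F(z,u(z))$.
\end{definition}

Let $\Delta\subset\Int\Omega$ be a disc as in Lemma \ref{lem:switch}. A \emph{route} to $p\in\Gamma$ is a smooth embedded arc from $\infty$ to $p$ which lies in $\Int\Omega$ apart from its endpoint and crosses $\Delta$ exactly once. Continuing the principal sheet along the route gives a point $c(p)\in C'$ over $p$.

\begin{proposition}\label{prop:start}
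There are $\Omega$ and $\Delta$ as above, with $L\subset\Int\Omega'$, together with
\begin{enumerate}
\item an extension of $x$ to a holomorphic section near $\Omega'$;
\item a thickening along $u=0$ whose section $\sigma$ is admissible;
\item a route to each $p\in\Gamma$, and a smooth homotopy of sections $\sigma_t$ from $\sigma|_\Gamma$ to $x|_\Gamma$, such that $\sigma_t(p)\in W_{c(p)}$ for all $t$ and $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first define a continuous section $f$ over $B^\circ\setminus\Int L^+$. Join $Q_1,\dots,Q_h$ into a tree by arcs in $\Delta_0$, and choose a closed disc $\Delta_2\subset\Delta_0$ disjoint from this tree. Let $f$ be $e\mu$ on $D_\infty$, let it be $x$ on $\partial L^+$, and let it be the chosen section on each $Q_i$. Outside $\Delta_2$, the rest of the surface retracts onto these sets together with finitely many arcs. As $U\to C$ is a fibration with connected fibres, $f$ extends over it with values in $U$.

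By Lemma \ref{lem:box} there is a disc $Q_0\subset\Int\Delta_2$ with a holomorphic section of the same class as $f|_{\partial\Delta_2}$. Define $f$ on $Q_0$ to be this section. Choose a tiny disc $\Delta_1\subset\Int\Delta_2\setminus Q_0$ over which $U$ has a holomorphic section. We can extend $f$ over the remaining pair of pants, within $U$, so that $f|_{\partial\Delta_1}$ has trivial class. We leave $f$ undefined inside $\Delta_1$.

Triangulate the complement of the interiors of $L^+,D_\infty,\Delta_1,Q_0,\dots,Q_h$, including the arcs of the tree among the edges. Take the triangulation so fine that $f$ maps each triangle into a chart of $U\to C$ of the form $\text{disc}\times\text{ball}$. Let $Z$ be the union of the edges and the discs $D_\infty,Q_0,\dots,Q_h$.

Since $M$ is affine, $e$ lifts to a morphism $j\colon M\to J$. Lift $f|_Z$ to a section $\xi$ of $J\subset\CC^N$ which is holomorphic on the discs and equals $j\mu$ on $D_\infty$. Approximate it by $\xi'$ as in Lemma \ref{lem:par}, and put
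\[
F(z,w)=R_0\bigl(z,\xi'(z)+\zeta(z)^\ell w\bigr).
\]
Consider the pairs $(m,\eta)$, with $m$ lying over $z$, for which $y=R_0(z,j(m)+\eta)$ is defined and $(y,m)\in\cT$. They form an open semialgebraic neighbourhood of $M\times\{0\}$. By (\L), if $\ell$ is large and $\varepsilon$ is small, then $F$ is defined near $Z\times\{0\}$ for $z\neq\infty$. Near $\infty$ it has the moderate lift $R(F(z,w),\mu(z))$.

Let $\Omega$ be a thin regular neighbourhood of $Z$, and let $\Delta$ be a thinner one of the tree. This gives (2). The set $\Omega'$ consists of a slightly shrunken $L^+$, one disc in each triangle, and one disc in $\Delta_1$. On these discs let $x$ be a holomorphic section of the corresponding chart, respectively of $U$. This gives (1).

Let $\Gamma_1$ be the component of $\Gamma$ in $\Delta_1$. If $\varepsilon$ is small and $\Omega$ is thin, then on every other component $\sigma$ and $x$ are homotopic within $U$, and any routes will do. For $p\in\Gamma_1$, choose routes which agree until they are near $\Gamma_1$ and then follow $\Gamma_1$. The points $c(p)$ then lie on one sheet of $C'|_{\Delta_1}$. Both $\sigma|_{\Gamma_1}$ and $x|_{\Gamma_1}$ have trivial class. By the choice of $G$, they are homotopic in the fibration formed by the $W_c$ over that sheet.
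\end{proof}

\section{Runge's theorem with a single pole}

We keep the data of Proposition \ref{prop:start}.

\begin{definition}
A \emph{move} consists of the following data:
\begin{itemize}
\item a point $p\in\Gamma$, and a closed arc $I\subset\Gamma$ with $p$ in its interior, contained in a disc in $C$;
\item an open set $O\subset\cX$ over this disc, and a holomorphic section $s\colon O\to M$ of $e$ lying over the sheet of $C'$ through $c(p)$;
\item smooth functions $\tau,\chi$ on $\Gamma$ with support in the interior of $I$.
\end{itemize}
For $\lambda\in\CC$, $\theta\in\Gamma$ and $y\in\cX_\theta$, we put
\[
\psi^\lambda(y)=\begin{cases}e\bigl((\tau(\theta)+\lambda\chi(\theta))\cdot s(y)\bigr)&\text{if }\theta\in I\text{ and }y\in O,\\ y&\text{if }\theta\notin I.\end{cases}
\]
\end{definition}

This map is smooth, and holomorphic in $(\lambda,y)$ on each fibre.

\begin{lemma}\label{lem:moves}
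There are moves $\psi_1,\dots,\psi_r$ with $\psi_r^0\circ\dots\circ\psi_1^0\circ\sigma=x$ on $\Gamma$ and with the following property. For every $\theta\in\Gamma$, the map
\[
(y,\lambda)\longmapsto\psi_r^{\lambda_r}\circ\dots\circ\psi_1^{\lambda_1}(y)\in\cX_\theta
\]
has, at $(\sigma(\theta),0)$, invertible derivative in $y$ and surjective derivative in $\lambda$.
\end{lemma}

\begin{proof}
Fix $(p,t)$, and let $y=\sigma_t(p)\in W_{c(p)}$. The velocity map of the very free family $H_{c(p)}$ is smooth. Hence there are $n$ points of $M_{c(p)}$ over $y$ with linearly independent velocities. Choose local sections $s_1,\dots,s_n$ of $e$ through them, and put $\phi_i^a(y')=e(a\cdot s_i(y'))$. The map
\[
(y',a_1,\dots,a_n)\longmapsto\bigl(y',\phi_n^{a_n}\circ\dots\circ\phi_1^{a_1}(y')\bigr)
\]
is a biholomorphism from a neighbourhood of $(y,0)$ onto a neighbourhood of $(y,y)$ in $\cX\times_B\cX$. It sends $a=0$ to the diagonal.

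Suppose that two smooth sections map a short arc around $p$ into a small neighbourhood of $y$, and agree outside a compact subset of the interior of the arc. Then the second is obtained from the first by $n$ moves with small $\tau$. These moves are locally biholomorphic on fibres. If we take $\chi=1$ on the compact subset, the derivative in their $n$ parameters is invertible there.

Now let $\kappa_1,\kappa_2,\dots$ be a fine partition of unity on $\Gamma$, and let $k$ be large. The sections
\[
\theta\longmapsto\sigma_{(j+\kappa_1(\theta)+\dots+\kappa_i(\theta))/k}(\theta),\qquad 0\leq j<k,
\]
form a finite chain from $\sigma$ to $x$. By the compactness of $\Gamma\times[0,1]$, the previous paragraph applies to any two consecutive members. The supports of the $\kappa_i$ cover $\Gamma$, which gives the surjectivity.
\end{proof}

The next proposition realizes one move by sections which are holomorphic on $\Omega\setminus\{\infty\}$ and meromorphic at $\infty$. The essential point is that the radius $\delta$ does not depend on $k$.

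\begin{proposition}\label{prop:slit}
Let $F$ be a thickening along $u$ whose section $\sigma$ is admissible, and let $\psi$ be a move with $\sigma(I)\subset O$. Let $\lambda$ be a continuous function on $\Omega$, holomorphic on $\Int\Omega$, and put
\[
u^+=(u,0,\lambda)\colon\Omega\to\CC^N\times\CC^d\times\CC.
\]
There are $\delta>0$ and a sequence of maps $F_k(z,w,w',w'')$ with the following properties.
\begin{enumerate}
\item Each $F_k$ is a thickening along every continuous map on $\Omega$, holomorphic on $\Int\Omega$, which is uniformly within $\delta$ of $u^+$.
\item On the $\delta$-tube around the graph of $u^+$ over the discs $Q_1,\dots,Q_h$, the $F_k$ converge uniformly to $F(z,w)$.
\item On the $\delta$-tube over $\Gamma$, the $F_k$ converge in $C^1$ to a smooth map $F^\sharp$ satisfying
\[
F^\sharp(\theta,w,0,w'')=\psi^{w''}(F(\theta,w)).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
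\emph{The slit.} Near $\infty$ the section $\sigma$ has the lift $\widetilde F(z,u(z))$ to $M$, and near $I$ it has the lift $s\circ\sigma$. The set where $\sigma$ leaves $U$ is discrete in $\Int\Omega\setminus\{\infty\}$. Perturb the route to $p$ so that it avoids this set, except possibly on two short end segments on which these lifts are defined.

Continue the points of $V$ given by the two lifts along the route, from its two ends up to $\partial\Delta$. By the definition of $c(p)$, they arrive over the same sheet of $C'|_\Delta$. Lemma \ref{lem:switch} lets us alter the route inside $\Delta$ so that the two continuations agree. Since $e$ is a fibration over $U$, we obtain an embedded arc $\gamma$ from $\infty$ to $p$, disjoint from $Q_1,\dots,Q_h$, and a continuous lift of $\sigma$ to $M$ over $\gamma\setminus\{\infty\}$ which agrees with the given lifts near both ends.

\emph{A holomorphic lift along the slit.} Extend $u$ continuously to a neighbourhood of $\Omega$. Define a $\CC^d$-valued function $\xi(z,w)$, for $w$ near $u(z)$, to be $\widetilde F$ for $z$ near $\infty$ and $s\circ F$ for $z$ near $I$. By linear interpolation, extend it over $\gamma$ so that it is continuous, holomorphic in $w$, and equal to the lift just constructed when $w=u(z)$.

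By (\L) and compactness there are $\ell$ and $\rho>0$ such that
\begin{equation}\label{eq:tube}
\bigl(F(z,w),\ \xi(z,w)+\zeta(z)^\ell\eta\bigr)\in\cT\qquad\text{for }|w-u(z)|\leq4\rho,\ |\eta|\leq4\rho,
\end{equation}
for all $z\neq\infty$ on $\gamma$, near $\infty$, or near $I$. We may assume that $F$ is defined on the closed $4\rho$-tube around the whole graph of $u$. Choose $u'$ holomorphic near $\Omega$ with $|u-u'|<\rho/2$ there, and use $w-u'(z)$ as the new coordinate $w$. Thus $|u|<\rho/2$. Put
\[
\BB=\{|w|<2\rho,\ |w'|<2\rho,\ |w''|<\sup|\lambda|+2\rho\},
\]
and define $\BB'$ in the same way with $3\rho/2$ in place of $2\rho$.

Let $Z$ be the union of $\gamma$, a small closed disc around $\infty$, and a thin closed disc around $I$. Approximate $\xi$ on $Z\times\{|w|<3\rho\}$ by $\xi'$ as in Lemma \ref{lem:par}, with error at most $\varepsilon|\zeta|^\ell$, where $\varepsilon<\rho$. By \eqref{eq:tube}, the formula
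\[
\Lambda_\varepsilon(z,w,w')=R\bigl(F(z,w),\ \xi'(z,w)+\zeta(z)^\ell w'\bigr)
\]
defines a holomorphic map to $M$ for $|w|,|w'|\leq2\rho$ and $z\neq\infty$ in a neighbourhood $Z'$ of $Z$. The set $Z'$ depends on $\varepsilon$, and we take it disjoint from $Q_1,\dots,Q_h$. The map $\Lambda_\varepsilon$ satisfies $e\circ\Lambda_\varepsilon=F$ and is submersive in $(w,w')$. Near $\infty$ it is moderate and lies over the principal sheet. As $\varepsilon\to0$, it converges in $C^1$ over $I$ to
\[
\Lambda_0=R(F,\ s\circ F+\zeta^\ell w').
\]

For $\varepsilon\geq0$, define $F^\sharp_\varepsilon$ over $\Gamma$ to be $e((\tau+w''\chi)\cdot\Lambda_\varepsilon)$ over $I$, and $F$ elsewhere. Put $F^\sharp=F_0^\sharp$. Then $F^\sharp_\varepsilon\to F^\sharp$ in $C^1$. Since $\Lambda_0=s\circ F$ when $w'=0$, the map $F^\sharp$ satisfies the identity in (3).

\emph{Pushing the pole.} Fix $\varepsilon>0$. Choose a closed disc $E\subset Z'$ with $\gamma\cup I\subset\Int E$, such that $\Gamma\cap E$ is a single arc transverse to $\partial E$. The complement of $(B\setminus\Int E)\cup(\Gamma\cap E)$ has two components. One contains $\infty$, and the other contains a point $q\notin\Omega$. By Theorem \ref{thm:merg} there are rational functions $\tau_k,\chi_k$, with poles only at $\infty$ and $q$, which converge in $C^1$ to $0$ on $B\setminus\Int E$ and to $\tau,\chi$ on $\Gamma\cap E$.

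Let $\Omega^+$ be a thin open neighbourhood of $\Omega$ whose closure misses $q$. Put $A_1=\Omega^+\setminus E$ and $A_2=\Omega^+\cap Z'$. On $(A_2\setminus\{\infty\})\times\BB$ define
\[
\Phi_k(z,w,w',w'')=e\bigl((\tau_k(z)+w''\chi_k(z))\cdot\Lambda_\varepsilon(z,w,w')\bigr).
\]
This is defined however large $\tau_k$ and $\chi_k$ become, because $\CC$ acts on $M$. The map $\Phi_k$ is submersive in $(w,w')$, and the expression inside $e$ is a moderate lift over the principal sheet.

On $(A_1\cap A_2)\times\BB$ we have $\Phi_k\to F$ uniformly. By Lemma \ref{lem:glue}, for large $k$ the maps $F(z,\alpha_k)$ over $A_1$ and $\Phi_k(z,\beta_k)$ over $A_2$ glue to a map $F_{\varepsilon,k}$ on $(\Omega^+\setminus\{\infty\})\times\BB'$. It has a moderate lift near $\infty$. By the Cauchy estimates it is submersive in the parameters on a slightly smaller set, which can be taken independent of $\varepsilon$.

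As $k\to\infty$, the maps $F_{\varepsilon,k}$ converge to $F$ over $Q_1,\dots,Q_h$, and in $C^1$ to $F^\sharp_\varepsilon$ over $\Gamma$. Taking a diagonal sequence with $\varepsilon\to0$ proves the proposition, with $\delta=\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:III}]
Let $H^1(\Gamma)$ be the Sobolev space of functions with one square-integrable derivative. It is a Banach algebra of continuous functions in which the smooth functions are dense. Let $\cA$ be the Banach space of continuous functions on $\Omega$ which are holomorphic on $\Int\Omega$ and have boundary values in $H^1(\Gamma)$. Let $\cA'$ be the analogous space for $\Omega'$, with the additional requirement of vanishing to the prescribed order at the given points of $L$.

Choose a tubular neighbourhood $\Theta(z,v)$ of $x$ over $\Omega'$. Thus $v$ ranges over a ball in $\CC^n$, the map $\Theta$ is a holomorphic open embedding, and $\Theta(z,0)=x(z)$. Fix a small $\varepsilon_0>0$, and let $\psi_1,\dots,\psi_r$ be the moves of Lemma \ref{lem:moves}. For $0\leq j\leq r$, consider the equation
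\begin{equation}\label{eq:main}
\Theta^{-1}\Bigl(\psi_r^{\lambda_r(\theta)}\circ\dots\circ\psi_{j+1}^{\lambda_{j+1}(\theta)}\bigl(F(\theta,u(\theta))\bigr)\Bigr)-v(\theta)=0\qquad(\theta\in\Gamma)
\end{equation}
in the unknowns $u\in\cA^N$, $\lambda_{j+1},\dots,\lambda_r\in\cA$ and $v\in(\cA')^n$. Near a solution, the left side is a holomorphic map of Banach spaces with values in $H^1(\Gamma)^n$. Call the solution \emph{regular} if the derivative of this map is surjective.

We claim that for each $j$ there are $N$, $F$ and a regular solution, with $\|v\|<\varepsilon_0$, such that $F$ is a thickening along $u$ with admissible section.

For $j=0$, take $F$ from Proposition \ref{prop:start} and the zero solution. The derivative is
\[
(u,\lambda,v)\longmapsto Au+\sum_{i=1}^r\lambda_i\eta_i-v .
\]
Here $A$ is a smooth matrix function of rank $n$ on $\Gamma$. Each $\eta_i$ is a smooth vector function supported in the arc of $\psi_i$, and the $\eta_i$ span $\CC^n$ at every point.

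Let $A^+$ be a smooth right inverse of $A$. The Cauchy integral gives bounded operators $P\colon H^1(\Gamma)\to\cA$ and $P'\colon H^1(\Gamma)\to\cA'$ such that $P+P'-1$, and the commutators of $P$ with smooth functions, are compact. Hence $APA^++P'$ is the identity plus a compact operator. The range of the derivative therefore contains a closed subspace of finite codimension, and so it is closed.

Every smooth vector function has the form $\sum\varphi_i\eta_i$ with $\varphi_i$ smooth. By Theorem \ref{thm:merg}, each $\varphi_i$ is a $C^1$ limit of elements of $\cA$ on the arc of $\psi_i$. So the range is also dense, and the solution is regular.

Suppose the claim holds for some $j<r$. Apply Proposition \ref{prop:slit} to $F$, $\psi_{j+1}$ and $\lambda_{j+1}$. Consider equation \eqref{eq:main} for $j+1$, with $F^\sharp$ in place of $F$. It has the solution $(u^+,\lambda_{j+2},\dots,\lambda_r,v)$. This solution is regular, because setting $w'=0$ recovers the equation for $j$.

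Now replace $F^\sharp$ by $F_k$. By part (3) of the proposition, the left sides converge uniformly on a fixed ball around this solution. By the Cauchy estimates, so do their derivatives on a smaller ball. Graves's open mapping theorem \cite{Gra} then gives, for large $k$, regular solutions of the equation for $F_k$ which converge to the given one. By parts (1) and (2), $F_k$ is a thickening along the new $u$, and its section is admissible. This proves the claim.

For $j=r$, equation \eqref{eq:main} says that the sections $F(z,u(z))$ over $\Omega\setminus\{\infty\}$ and $\Theta(z,v(z))$ over $\Omega'$ agree on $\Gamma$. By Morera's theorem they define a holomorphic section of $\cX$ over $B^\circ$. Near $\infty$ it is the image under $e$ of a meromorphic section of $M$. It therefore extends to a holomorphic map from $B$ to a projective closure of $\cX$, and is algebraic by Chow's theorem. It has the prescribed jets, and it is as close to $x$ on $L$ as we wish when $\varepsilon_0$ is small.
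\end{proof}

\section{Integral points}

Let $X$ be smooth and $\A^1$-connected over $K$. A smooth compactification of $X$ is rationally connected, so it has a $K$-point by \cite{GHS}. Hence $X(K_v)\neq\emptyset$ for all $v$. In particular, strong approximation away from $S$ implies strong approximation away from any larger finite set.

To prove strong approximation away from $S$, it suffices to treat the following data: a finite set $T$ disjoint from $S$, a smooth surjective quasi-projective model $\cX$ over $C=B\setminus(S\cup T)$, and points $x_v\in X(K_v)$ for $v\in T$. We must find a section over $C$ which is arbitrarily close to the $x_v$. We are free to enlarge $T$, choosing integral points at the new places. By the implicit function theorem, we may assume that the $x_v$ are given by convergent Laurent series.

\begin{proposition}\label{prop:sc}
If $X$ is simply connected and $\infty$ is isotropic, then $X$ satisfies strong approximation away from $\infty$.
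\end{proposition}

\begin{proof}
By N\'eron's smoothening process and further dilatations \cite[Chapter~3]{BLR}, we can extend $\cX$ to a smooth surjective quasi-projective model over $B\setminus\{\infty\}$ on which each $x_v$ is a local section at $v$. Apply Theorem \ref{thm:III} to a union $L$ of small discs around the points of $T$, with interpolation to high order at their centres.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\cX\to C$ be a smooth model of $X$ which is a locally trivial fibration, and let $s\in B\setminus C$. Suppose we are given convergent points $x_v\in X(K_v)$ for some places $v\notin C\cup\{s\}$. Then there is a finite \'etale cover $\mathcal Y\to\cX$ whose generic fibre $Y$ is a simply connected variety, such that every $x_v$ lifts to $Y(K_v)$.
\end{lemma}

\begin{proof}
As $C$ is affine, there is an exact sequence
\[
1\to\pi_1(\cX_b)\to\pi_1(\cX)\to\pi_1(C)\to1 ,
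\]
whose kernel is finite by Lemma \ref{lem:basic}. The group $\pi_1(C)$ is free on a set containing a loop around each point of $B\setminus(C\cup\{s\})$. Each $x_v$ lifts the loop around $v$ to $\pi_1(\cX)$. Extend these lifts to a splitting of the sequence. By the Riemann existence theorem, the image of the splitting defines a finite \'etale cover $\mathcal Y$. Its fibres are the universal covers of the $\cX_b$. Each $x_v$ lifts to it over a punctured disc, and the lift is meromorphic because the cover is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
Let $\infty\in S$ be isotropic. The simply connected case is Proposition \ref{prop:sc}. Otherwise, choose $s\in S\setminus\{\infty\}$ and a convergent $K_\infty$-point $h$ of a very free family. Enlarge $T$ so that $\cX\to C$ is locally trivial. Apply Lemma \ref{lem:descent} to the points $x_v$, for $v\in T$, and to $x_\infty=e(h,0)$. By Lemma \ref{lem:basic}(2), the place $\infty$ is isotropic for $Y$. Proposition \ref{prop:sc} gives a section of $\mathcal Y$ over $C$ close to the lifts of the $x_v$ with $v\in T$. Its image is the required section of $\cX$.
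\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:II}]
We may assume that $S=\{\infty\}$. By Proposition \ref{prop:iso} and Lemma \ref{lem:basic}(3), the variety $X=\Xbar\setminus(D\cup Z)$ is $\A^1$-connected. Apply Lemma \ref{lem:descent} with $s=\infty$. As in the previous proof, it suffices to show that $\infty$ is isotropic for $Y$.

Let $\overline Y$ be the normalization of $\Xbar$ in $Y$. By purity of the branch locus, it is \'etale over $\Xbar\setminus D$. By Abhyankar's lemma, $\overline Y$ is smooth and the reduced preimage $D'$ of $D$ is finite \'etale over $D$. The divisor $D'$ is ample, hence geometrically connected. Since $D$ is rationally connected, it is simply connected, so $D'\cong D$. Thus Proposition \ref{prop:iso} applies to $(\overline Y,D')$, and Lemma \ref{lem:basic}(3) completes the proof.
\end{proof}

We finish with the obstruction that makes the degree bound optimal.

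\begin{proposition}\label{prop:obs}
Let $X=\Xbar\setminus D$, with $\Xbar$ smooth and projective over $K$ and $D$ a simple normal crossings divisor. Suppose that $X(K)\neq\emptyset$ and that $X$ satisfies strong approximation away from a finite set $S$. Then $H^0(\Xbar,\Omega^1_{\Xbar}(\log D)^{\otimes m})=0$ for all $m\geq1$.
\end{proposition}

\begin{proof}
After enlarging $S$, choose a nonsingular projective model $\pi\colon\overline{\cX}\to B$ on which the closure of $D$ and the fibres over $S$ form a simple normal crossings divisor $\mathcal D$. We may assume that $\pi$ is smooth and $\mathcal D$ has relative normal crossings over $B\setminus S$. Let $\mathcal E$ be the kernel of $T_{\overline{\cX}}(-\log\mathcal D)\to\pi^*T_B(-\log S)$. A nonzero tensor gives a nonzero map $\omega\colon\mathcal E^{\otimes m}\to\pi^*\cO(kS)$ for some $k$. Fix $b\notin S$ such that $\omega$ is nonzero on the fibre over $b$, and fix $j\geq1$.

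By strong approximation, every $j$-jet at $b$ of a section of $\overline{\cX}\setminus\mathcal D$ comes from a section over $B\setminus S$. Such sections form countably many smooth families with constant contact orders along $\mathcal D$. One of these families dominates the space of $j$-jets. For its general member $\sigma$, the map $\omega$ is nonzero at $\sigma(b)$, and $H^0(B,\sigma^*\mathcal E)$ surjects onto the $j$-jets of $\sigma^*\mathcal E$ at $b$. So there are sections $\xi_1,\dots,\xi_m$ of $\sigma^*\mathcal E$, vanishing to order $j$ at $b$, with $\omega(\xi_1,\dots,\xi_m)\neq0$. This forces $mj\leq k\cdot\#S$, which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ci}]
Let $D$ be the hyperplane section at infinity. By adjunction, $K_{\Xbar}+D\sim(\sum d_i-N)D$. If $\sum d_i<N$, then $D$ is Fano, hence rationally connected \cite[V.2]{Kol96}, and Theorem \ref{thm:II} applies. Otherwise $K_{\Xbar}+D$ is effective, and Proposition \ref{prop:obs} applies.
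\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tsen}]
The hypersurface $P=ax_0^d$ in $\PP^N$ is smooth over $\CC(t)$ and transverse to $x_0=0$. If the equation is everywhere locally solvable, its local solutions form a nonempty open set of adelic points away from $t=\infty$. By Corollary \ref{cor:ci}, this set contains a $\CC(t)$-point, which is a solution in $\CC[t]$. The converse is clear.
\end{proof}

\end{document}
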